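\documentclass[12pt]{amsart}
\usepackage[T1]{fontenc}
\usepackage{amsmath,amssymb,amsthm}
\usepackage[margin=1in]{geometry}

\numberwithin{equation}{section}
\newtheorem{Theorem}{Theorem}[section]
\newtheorem{Prop}[Theorem]{Proposition}
\newtheorem{Corollary}[Theorem]{Corollary}
\newtheorem{Lemma}[Theorem]{Lemma}
\newtheorem{Definition}[Theorem]{Definition}
\theoremstyle{definition}
\newtheorem*{overview}{Overview}
\newtheorem*{Question}{Question}
\theoremstyle{remark}
\newtheorem{Remark}[Theorem]{Remark}
\newtheorem{Example}[Theorem]{Example}

\newcommand{\rr}{\mathbb{R}}
\newcommand{\zz}{\mathbb{Z}}
\newcommand{\eps}{\varepsilon}
\DeclareMathOperator{\diam}{diam}
\DeclareMathOperator{\Conf}{Conf}

\begin{document}
\title{Configuration spaces and covers of metric spaces by few trees}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We show that the worst-case distortion of a cover of an $n$-point metric space by a fixed number $k$ of trees is $n^{\Theta(1/k^2)}$, improving the upper bound of roughly $n^{1/k}$.
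We also show that the number of trees needed to cover a doubling space with bounded distortion is its Nagata dimension or one more. For $\rr^m$ it is therefore $m$ or $m+1$.
The lower bound on the distortion uses the space of pairs of points and its involution.
\end{abstract}

\maketitle

\section{Introduction}

Tree covers go back to the work of Arya, Das, Mount, Salowe and Smid~\cite{ADMSS} and of Gupta, Kumar and Rastogi~\cite{GKR}.
They reduce questions about distances in a metric space to the same questions in a few trees.
In this article we find out how few trees are enough.

We begin with the problem.
A \emph{tree cover} of a finite metric space $(X,d)$, of size $k$ and distortion $D$, is a list of tree metrics $t_1,\dots,t_k$ on $X$ such that
\[
d(x,y)\leq \min_i t_i(x,y)\leq D\,d(x,y)\quad\text{for all } x,y\in X.
\]
Let $D(n,k)$ be the least $D$ such that every space with at most $n$ points has such a cover.
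It is classical that $D(n,1)=\Theta(n)$, see~\cite{RR}.
Bartal, Fandina and Neiman~\cite{BFN} proved that $D(n,k)=O(n^{1/k}\log^{1-1/k}n)$.
They showed that the exponent $1/k$ is optimal for \emph{Ramsey} covers, in which each point has one tree that approximates all distances from it.
For ordinary covers their lower bound was only logarithmic in $n$, and the true order was left open.
Chen, Tan and Xu~\cite{CTX} used a topological argument to show that $D(n,k)=\Omega(n^{1/2^{k-1}})$ for fixed $k$.
Huang~\cite{H} improved the exponent to $1/(k(p-1))$, where $p$ is the least prime larger than $k$.
This leaves the exponent between the orders $1/k^2$ and $1/k$.

Our lower bound for $D(n,k)$ uses an obstruction from coarse geometry.
Banerjee~\cite{B}, following Bestvina, Kapovich and Kleiner~\cite{BKK}, studies a metric space $X$ by dividing $X\times X$ into the pairs near the diagonal and the pairs far from it.
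Swapping the coordinates acts freely on the far pairs, and the powers of the class of this double cover obstruct coarse embeddings.
A tree cover is not a coarse embedding, since each tree may tear apart most of the near pairs.
However, every near pair survives in some tree, and we show that this forces Banerjee's obstruction to vanish in degree about $8k^2$.
We then show by a construction that the order $k^2$ is correct.

\begin{Theorem}\label{t:main}
For all $n\geq 3$ and $k\geq 1$,
\[
\tfrac{1}{46}\,n^{1/(4k^2)}\ \leq\ D(n,k)\ \leq\ 2^{15}\,n^{128/k^2}\ln n .
\]
\end{Theorem}

The upper bound is the new part of this theorem.
The exponent in the lower bound has the same order as that of~\cite{H}, with a worse constant.
We prove it because we need a prefactor that does not depend on $k$.

A second problem is to keep the distortion bounded and minimize the number of trees.
For a metric space $X$, let $\tau(X)$ be the least $k$ for which there is a $D$ such that every finite subset of $X$ has a tree cover of size $k$ and distortion $D$.
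It was shown in~\cite{BKT} and~\cite{LMSZ} that $\tau(\rr^2)=2$.
Bikeev, Kupavskii and Turevskii~\cite{BKT} left higher dimensions open, and proved that a stronger kind of cover of $\rr^m$ needs at least $(m+1)/2$ trees.
By studying the pairs near the diagonal we obtain the following, where $\dim_N$ is the Nagata dimension.

\begin{Theorem}\label{t:nagata}
If $X$ is a doubling metric space, then $\dim_N X\leq \tau(X)\leq \dim_N X+1$.
\end{Theorem}

Here the lower bound is the new part. Some consequences and related results are listed below.
\begin{itemize}
\item For distortion $D$ with $2^{30}\ln^2 n\leq D\leq n$, the number of trees needed in the worst case is $\Theta(\sqrt{\log n/\log D})$ (Corollary~\ref{c:number}).
Moreover, $O(\sqrt{\log n})$ trees give distortion $O(\log n)$. The bound of~\cite{BFN} needs of the order of $\log n$ trees for this.
\item We have $D(n,3)=O(n^{1/4}\log n)$ (Example~\ref{e:three}). This matches the lower bound of~\cite{CTX} up to the logarithm.
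\item We have $m\leq\tau(\rr^m)\leq m+1$ for every $m$ (Example~\ref{e:euclid}).
\end{itemize}
We do not determine the constant in the exponent of Theorem~\ref{t:main}, and we do not decide between $m$ and $m+1$ for $m\geq 3$.

Our construction borrows two ideas.
The random ultrametrics are those of Mendel and Naor~\cite{MN}, which also underlie~\cite{BFN}.
The pattern ``one whole row, and one representative of each earlier row'' is that of the crumbling wall quorum systems of Peleg and Wool~\cite{PW}.
A similar pattern appears in the triangulations of projective space by Adiprasito, Avvakumov and Karasev~\cite{AAK}.
The recent papers~\cite{BKT,CTX,H,LMSZ} are quoted from memory, and the proofs of the two theorems do not use them.

\begin{overview}
Section~\ref{s:prelim} collects facts about trees, ultrametrics and dimension.
Section~\ref{s:vk} describes the van Kampen obstruction at a fixed scale.
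Sections~\ref{s:lower} and~\ref{s:upper} prove the two bounds in Theorem~\ref{t:main}.
In section~\ref{s:diag} we bound topological dimension by the number of trees, and in section~\ref{s:nagata} we deduce Theorem~\ref{t:nagata}.
\end{overview}

\section{Preliminaries}\label{s:prelim}

\subsection{Tree metrics}
A \emph{tree metric} on a finite set is a metric induced by an injection into a tree with positive edge lengths.
Every ultrametric on a finite set is a tree metric.
We allow the tree to have extra vertices. Forbidding them changes distortions by a factor of at most $8$, by a theorem of Gupta~\cite{G}.
In a tree cover of distortion $D$, we say that $t_i$ \emph{serves} the pair $(x,y)$ if $t_i(x,y)\leq D\,d(x,y)$.

The following lemma is standard.

\begin{Lemma}\label{l:two}
Let $t$ be a tree metric on a finite set $X$ and let $L>0$.
There are two partitions of $X$ into clusters of $t$-diameter at most $6L$ such that any $x,y$ with $t(x,y)\leq L$ share a cluster in at least one of them.
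\end{Lemma}

\begin{proof}
Root the tree. For $\theta\in\{0,1\}$, put two points in the same cluster if their depths lie in the same interval $[(2j+\theta)L,(2j+\theta+2)L)$, $j\in\zz$, and they have the same ancestor at depth $\max\{0,(2j+\theta-1)L\}$.
Each point is within $3L$ of that ancestor, which bounds the diameters.

Suppose $t(x,y)\leq L$, and let $h\leq h'$ be the depths of the two points.
The interval $(h,h']$ contains at most one multiple of $L$, so for one value of $\theta$ both depths have the same index $j$.
The paths from the root to $x$ and $y$ agree up to depth $h-L\geq(2j+\theta-1)L$. Hence $x$ and $y$ share a cluster.
\end{proof}

\subsection{Random ultrametrics}
\begin{Definition}
Let $u\geq d$ be an ultrametric on $X$.
A point $x$ is $L$-faithful for $u$ if $u(x,y)\leq L\,d(x,y)$ for all $y\in X$.
\end{Definition}

The next lemma is a weak form of a result in~\cite{MN}. We include the usual proof, based on~\cite{CKR} and~\cite{FRT}, to fix the constants.

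\begin{Lemma}\label{l:random}
Let $X$ have at most $n$ points, where $n\geq 3$. Let $0<\eps\leq 1$ and $L=64\eps^{-1}\ln n$.
There is a random ultrametric $u\geq d$ for which each point is $L$-faithful with probability at least $1-\eps$.
\end{Lemma}

\begin{proof}
For each $\ell\in\zz$, put $\Delta=8^\ell$. Choose $R$ uniformly in $[\Delta/4,\Delta/2]$ and, independently, a uniformly random order on $X$.
Assign each point to the first point within distance $R$ of it.
This gives a partition $P_\ell$ into clusters of diameter at most $\Delta$, with a single cluster when $\ell$ is large.
For $x\neq y$, let $u(x,y)$ be the least $8^\ell$ such that $x$ and $y$ share a cluster of $P_{\ell'}$ for all $\ell'\geq\ell$.
Then $u$ is an ultrametric and $u\geq d$.

Fix $x$ and list the points as $x=z_1,z_2,\dots$ in order of distance from $x$.
Put $\alpha=L/8\geq 8$ and $s=\Delta/\alpha$.
Suppose that $P_\ell$ splits the closed ball $B(x,s)$, and let $z_j$ be the first point in the random order within distance $R+s$ of $x$.
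Then $d(x,z_j)>R-s$, since otherwise the whole ball is assigned to $z_j$.
Thus three things happen:
\[
|R-d(x,z_j)|\leq s,\qquad z_j\text{ precedes }z_1,\dots,z_{j-1},\qquad \Delta/8<d(x,z_j)\leq\Delta .
\]
For given $j$ and $\ell$, the first two have joint probability at most $8/(\alpha j)$.
The third never holds for $j=1$, and it holds for one value of $\ell$ if $j\geq 2$.
So the probability that some ball $B(x,8^\ell/\alpha)$ is split by $P_\ell$ is at most $(8/\alpha)\ln n=\eps$.
If none is split, then $u(x,y)\leq 8\alpha\,d(x,y)$ for all $y$.
\end{proof}

\subsection{Dimension}
We write $\dim$ for the topological dimension of separable metric spaces, with $\dim\emptyset=-1$.
We use the following classical facts. The first two are in~\cite[Chapters III and VI]{HW} and the third is from~\cite{O}.
\begin{enumerate}
\item[(D1)] A countable union of closed subsets of dimension at most $j$ has dimension at most $j$.
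\item[(D2)] A compact space of finite dimension $m\geq1$ contains an $m$-dimensional \emph{Cantor manifold}. This is a compact set which is not disconnected by removing any subset of dimension at most $m-2$, and all of whose nonempty relatively open subsets have dimension $m$.
\item[(D3)] Let $\delta>0$. A compact space of dimension at most $k$ is covered by $k+1$ finite families, each consisting of pairwise disjoint closed sets of diameter at most $\delta$.
\end{enumerate}

An \emph{$s$-chain} is a finite sequence of points in which consecutive distances are at most $s$.
A space is \emph{$(q,s,S)$-colorable} if it has a coloring with $q$ colors in which every monochromatic $s$-chain has diameter at most $S$.
The \emph{Nagata dimension} $\dim_N X$ is the least $m$ for which there is a $c$ such that $X$ is $(m+1,r,cr)$-colorable for all $r>0$; see~\cite{LS}.

A space is \emph{doubling} if every ball is covered by a bounded number of balls of half the radius.
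A doubling space has finite Hausdorff dimension, and hence finite topological dimension.

\section{The van Kampen obstruction at a fixed scale}\label{s:vk}

The coarse van Kampen class of~\cite{B} concerns pairs whose distance tends to infinity.
To count points we need to keep track of the scale, so we use the following version.

\begin{Definition}
For a metric space $Z$ and $r>0$, let $\tilde Z_r=\{(z,z')\in Z^2\mid d(z,z')\geq r\}$, and let $\Conf_r(Z)$ be its quotient by the swap.
We write $vk^m_r(Z)\in H^m(\Conf_r(Z);\zz_2)$ for the $m$-th power of the class of this double cover.
\end{Definition}

\begin{Lemma}\label{l:gauss}
Suppose $g\colon Z\to\rr^m$ is continuous and $g(z)\neq g(z')$ whenever $d(z,z')\geq r$. Then $vk^m_r(Z)=0$.
\end{Lemma}

\begin{proof}
The direction of $g(z)-g(z')$ defines an equivariant map $\tilde Z_r\to S^{m-1}$.
So $vk^m_r(Z)$ is pulled back from $H^m(\rr P^{m-1};\zz_2)=0$.
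\end{proof}

The next example is a finite version of the obstruction for products of free groups in~\cite{BKK}.

\begin{Example}\label{e:tripod}
Let $Y$ be a tripod with legs of length $M>0$ and ends $y_0,y_1,y_2$. Give $Z=Y^e$ the sup metric.
We claim that $vk^{2e-1}_M(Z)\neq0$.

Consider the path in $Y^2$ through
\[
(y_0,y_1),\quad (y_0,y_2),\quad (y_1,y_2),\quad (y_1,y_0),
\]
where in each step one coordinate moves along a geodesic and the other stays at the end of the third leg.
Together with its image under the swap, this path gives an equivariant map $S^1\to\tilde Y_M$.
Contracting $Y$ to its center extends it to a map $B^2\to Y^2$ that carries the antipodal map to the swap.
The product of $e$ copies is an equivariant map $(B^2)^e\to Z^2$ which sends the boundary sphere $S^{2e-1}$ into $\tilde Z_M$.
Hence $vk^{2e-1}_M(Z)$ pulls back to the nonzero class in $H^{2e-1}(\rr P^{2e-1};\zz_2)$.
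\end{Example}

\section{Lower bound for $D(n,k)$}\label{s:lower}

We now show that a tree cover makes the obstruction vanish.

\begin{Prop}\label{p:vanish}
Let $X$ be a finite subset of a metric space $Z$ such that $d(z,X)<1$ for all $z\in Z$.
If $X$ has a tree cover of size $k$ and distortion $D$, then $vk_r^{8k^2-1}(Z)=0$ for all $r\geq 12D+2$.
\end{Prop}

\begin{proof}
Put $q=2k$ and apply Lemma~\ref{l:two} to each tree with $L=2D$.
We get $q$ partitions of $X$ into clusters of $d$-diameter at most $12D$, such that any two points at distance at most $2$ share a cluster in one of them.
Below, $C$ ranges over all clusters, and clusters from different partitions count as different.

For $z\in Z$, let $\mu_z$ be the probability measure on $X$ that gives $x$ a weight proportional to $\max\{0,1-d(z,x)\}$.
It depends continuously on $z$, and any two points of its support share a cluster. Therefore
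\[
\sum_C\mu_z(C)=q,\qquad \sum_C\mu_z(C)^2=\sum_{x,y\in X}\mu_z(x)\mu_z(y)\,\#\{C\mid x,y\in C\}\geq 1 .
\]
It follows that $\mu_z(C)\geq1/q$ for some $C$. Set
\[
\phi_C(z)=\max\Bigl\{0,\ \mu_z(C)-\frac1{q+1}\Bigr\}.
\]
For each $z$, at least one of these numbers is positive.
At most $q$ of them are positive in each partition, so at most $q^2=4k^2$ are positive in all.

Choose distinct points $v_C$ on the moment curve in $\rr^{8k^2-1}$. Any $8k^2$ of them are affinely independent. Define
\[
g(z)=\frac{\sum_C\phi_C(z)\,v_C}{\sum_C\phi_C(z)} .
\]
If $\phi_C(z)$ and $\phi_C(z')$ are both positive, then $d(z,z')<12D+2$.
So if $d(z,z')\geq r$, the points $g(z)$ and $g(z')$ lie in the convex hulls of two disjoint sets, each with at most $4k^2$ of the $v_C$.
These convex hulls are disjoint, and Lemma~\ref{l:gauss} applies.
\end{proof}

\begin{proof}[Proof of the lower bound in Theorem~\ref{t:main}]
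Put $e=4k^2$, $D=D(n,k)$ and $M=\lfloor (n^{1/e}-1)/3\rfloor$. We claim that $M<12D+2$.
This is clear if $M=0$.
Otherwise, take $Z$ as in Example~\ref{e:tripod}, and let $X$ consist of the points all of whose coordinates are at integer distance from the center.
Then $|X|=(3M+1)^e\leq n$, and every point of $Z$ is within $1/2$ of $X$.
Since $vk_M^{8k^2-1}(Z)\neq0$, Proposition~\ref{p:vanish} gives the claim. Hence
\[
n^{1/e}<3M+4<36D+10\leq 46D.\qedhere
\]
\end{proof}

\section{Upper bound for $D(n,k)$}\label{s:upper}

In the proof of Proposition~\ref{p:vanish}, the order $k^2$ appears because each of the partitions may be divided among about $k$ clusters near a given point.
This suggests dividing each tree into about $k$ parts, with a different ultrametric on each part.

\begin{Lemma}\label{l:glue}
Let $X$ be finite, let $X_1',\dots,X_b'$ be disjoint subsets, and let $u_1,\dots,u_b\geq d$ be ultrametrics on $X$.
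There is an ultrametric $t\geq d$ on $X$ that agrees with $u_\rho$ on $X'_\rho$ for every $\rho$.
\end{Lemma}

\begin{proof}
Give all remaining pairs of distinct points the same distance, larger than every value of every $u_\rho$.
\end{proof}

The gain is already visible with three trees.

\begin{Example}\label{e:three}
Take four independent ultrametrics $u_1,\dots,u_4$ from Lemma~\ref{l:random}, with $\eps=(2n)^{-1/4}$.
With probability at least $1/2$, every point is $L$-faithful for one of them.
So there is a partition $X=X_1\sqcup\dots\sqcup X_4$ in which the points of $X_\rho$ are $L$-faithful for $u_\rho$.
Use Lemma~\ref{l:glue} to build three ultrametrics:
\begin{align*}
t_1&=u_1\text{ on }X_1\cup X_2, & t_1&=u_3\text{ on }X_3\cup X_4,\\
t_2&=u_1\text{ on }X_1\cup X_3, & t_2&=u_2\text{ on }X_2\cup X_4,\\
t_3&=u_4\text{ on }X_1\cup X_4, & t_3&=u_2\text{ on }X_2\cup X_3.
\end{align*}
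The entry for $X_\rho\cup X_\sigma$ approximates the distances in $X_\rho\times X_\sigma$ within a factor $L$.
An entry that uses $u_\rho$ does the same for $X_\rho\times X_\rho$, and each $u_\rho$ is used.
Hence $D(n,3)\leq 64(2n)^{1/4}\ln n$.
\end{Example}

In general we divide $X$ into about $k$ \emph{rows}.
Each row has about $k$ ultrametrics, and each of its points is faithful for most of them.

\begin{Theorem}\label{t:construction}
Let $K=2^s\geq4$, $b=K/4$ and $m=b(b+1)/2$, and let $n\geq3$.
Every metric space $X$ with at most $n$ points has a cover by $K$ ultrametrics with distortion at most $2^{15}n^{1/m}\ln n$.
\end{Theorem}

\begin{proof}
We index the $K$ ultrametrics of the cover by the vectors $p\in\mathbb F_2^s$, which we call \emph{positions}.

\smallskip
\textbf{Step 1 (the rows).}
Put $\eps=2^{-8}n^{-1/m}$ and $L=64\eps^{-1}\ln n=2^{14}n^{1/m}\ln n$.
For each $\rho\in\{1,\dots,b\}$ and each position $p$, take an independent ultrametric $u_{\rho,p}$ from Lemma~\ref{l:random}.
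Say that $x$ \emph{fits row $\rho$} if there are at most $b-\rho$ positions $p$ such that $x$ is not $L$-faithful for $u_{\rho,p}$.

A given point fails to fit row $\rho$ with probability at most $2^K\eps^{\,b-\rho+1}$, and these events are independent for different $\rho$.
Since $\sum_\rho(b-\rho+1)=m$, the probability that it fits no row is at most
\[
2^{Kb}\eps^m=2^{4b^2-8m}\,n^{-1}<n^{-1}.
\]
So we can fix an outcome in which every point fits some row.
Let $X_\rho$ be the set of points for which $\rho$ is the first row that fits. These sets partition $X$.

\smallskip
\textbf{Step 2 (the positions of a row).}
Choose distinct nonzero vectors $v_1,\dots,v_b\in\mathbb F_2^s$ and put $O_\rho=\{p\mid \langle p,v_\rho\rangle=1\}$.
Any two of the $v_\rho$ are linearly independent, so
\[
|O_\rho|=2b,\qquad |O_\rho\setminus O_\sigma|=b\quad\text{for }\rho\neq\sigma .
\]

\smallskip
\textbf{Step 3 (the representatives).}
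Let $y\in X_\sigma$. For each $\rho<\sigma$ with $X_\rho\neq\emptyset$, let $y_\rho$ be a point of $X_\rho$ nearest to $y$.
Going through these $\rho$ in increasing order, choose distinct positions
\[
p_\rho(y)\in O_\rho\setminus O_\sigma
\quad\text{such that $y_\rho$ is $L$-faithful for $u_{\rho,\,p_\rho(y)}$.}
\]
This is possible. Of the $b$ candidates for $p_\rho(y)$, at most $b-\rho$ are excluded because $y_\rho$ fits row $\rho$, and at most $\rho-1$ have already been used.

We say that $y$ \emph{follows} row $\sigma$ at every position in $O_\sigma$, and that it follows row $\rho$ at the position $p_\rho(y)$.
At each position, $y$ follows at most one row.
By Lemma~\ref{l:glue}, for each $p$ there is an ultrametric $t_p\geq d$ such that
\[
t_p(x,y)=u_{\rho,p}(x,y)\quad\text{whenever $x$ and $y$ both follow row $\rho$ at $p$.}
\]

\smallskip
\textbf{Step 4 (the distortion).}
Let $x\in X_\rho$ and $y\in X_\sigma$ with $\rho\leq\sigma$.

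Suppose $\rho=\sigma$. Since $|O_\rho|>b-\rho$, there is a $p\in O_\rho$ such that $x$ is $L$-faithful for $u_{\rho,p}$.
Both points follow row $\rho$ at $p$, so $t_p(x,y)\leq L\,d(x,y)$.

Suppose $\rho<\sigma$, and let $p=p_\rho(y)$. Then $y$ follows row $\rho$ at $p$, and so does $x$, because $p\in O_\rho$.
By the choice of $y_\rho$ we have $d(y_\rho,y)\leq d(x,y)$, and hence $d(y_\rho,x)\leq 2d(x,y)$.
Since $y_\rho$ is $L$-faithful for $u_{\rho,p}$,
\[
t_p(x,y)=u_{\rho,p}(x,y)\leq\max\{u_{\rho,p}(y_\rho,x),\,u_{\rho,p}(y_\rho,y)\}\leq 2L\,d(x,y).\qedhere
\]
\end{proof}

\begin{proof}[Proof of the upper bound in Theorem~\ref{t:main}]
A minimum spanning tree has distortion at most $n-1$, which proves the bound for $k\leq 3$.
For $k\geq4$, apply Theorem~\ref{t:construction} with the largest power of two $K\leq k$.
Then $m>K^2/32>k^2/128$.
\end{proof}

\begin{Corollary}\label{c:number}
Let $2^{30}\ln^2n\leq D\leq n$, and let $k$ be the least integer with $D(n,k)\leq D$. Then
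\[
\sqrt{\frac{\ln n}{8\ln D}}\ \leq\ k\ \leq\ \left\lceil 16\sqrt{\frac{\ln n}{\ln D}}\ \right\rceil .
\]
\end{Corollary}

\begin{proof}
By Theorem~\ref{t:main}, $n^{1/(4k^2)}\leq46D\leq D^2$, which gives the first inequality.
If $k'$ is the right-hand side, then $n^{128/k'^2}$ and $2^{15}\ln n$ are both at most $\sqrt D$. So $D(n,k')\leq D$.
\end{proof}

\section{Pairs near the diagonal}\label{s:diag}

When the distortion is bounded, all scales are available and we can remove the trees one at a time. Our goal in this section is the following.

\begin{Theorem}\label{t:top}
If $X$ is a compact metric space of finite dimension, then $\dim X\leq\tau(X)$.
\end{Theorem}

Suppose that every finite subset of $X$ has a tree cover of size $k$ and distortion $D$. Fix a countable dense subset $S\subset X$.

\begin{Lemma}\label{l:limit}
There are complete $\rr$-trees $T_1,\dots,T_k$ and maps $f_i\colon S\to T_i$ such that
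\[
d(x,y)\leq\min_i d_{T_i}(f_i(x),f_i(y))\leq D\,d(x,y)\quad\text{for all }x,y\in S.
\]
\end{Lemma}

\begin{proof}
Take covers of an increasing sequence of finite sets exhausting $S$.
After passing to a subsequence, the $i$-th tree metrics converge pointwise to a function $t_i\colon S^2\to[0,\infty]$, and $d\leq\min_i t_i\leq Dd$.
The condition $t_i(x,y)<\infty$ is an equivalence relation.
On each class, $t_i$ is a metric satisfying the four-point condition, so the class embeds isometrically in an $\rr$-tree~\cite[Chapter 2]{C}.
Join these trees to a new root by segments of length $\diam X$, and let $T_i$ be the completion.
\end{proof}

Let $P$ and $Q$ be two sets that are far apart in one tree.
The pairs that this tree tears apart include $P\times Q$ and $Q\times P$, which the involution exchanges.
We will treat such rectangles one at a time.
So the inductive statement concerns the set where the closure of an arbitrary rectangle $A\times B$ meets the diagonal of $X^2$. This set is $\bar A\cap\bar B$.

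\begin{Prop}\label{p:rectangle}
Let $A,B\subset S$, $I\subset\{1,\dots,k\}$ and $\eta>0$.
Suppose that each pair $(a,b)\in A\times B$ with $d(a,b)<\eta$ is served by some $T_i$ with $i\in I$.
Then $\dim(\bar A\cap\bar B)\leq|I|$.
\end{Prop}

\begin{proof}
We use induction on $j=|I|$. Put $Z=\bar A\cap\bar B$.
If $j=0$, there are no pairs with $d(a,b)<\eta$, and $Z$ is empty.

Let $j\geq1$, choose $i\in I$, and write $T=T_i$ and $f=f_i$.
Call two subsets of $S$ \emph{separated} if their images in $T$ are at positive distance.
If $A'\subset A$ and $B'\subset B$ are separated, then $T$ serves no sufficiently close pair in $A'\times B'$. By induction,
\begin{equation}\label{e:ind}
\dim(\overline{A'}\cap\overline{B'})\leq j-1 .
\end{equation}

\smallskip
\textbf{Step 1.} \emph{If $A',A''\subset A$ are separated, then $\dim(Z\cap\overline{A'}\cap\overline{A''})\leq j-1$.}

Let $\gamma>0$ be the distance between $f(A')$ and $f(A'')$.
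Let $B'$ be the set of $b\in B$ with $d_T(f(b),f(A'))\geq\gamma/2$, and put $B''=B\setminus B'$.
Then $B'$ is separated from $A'$, and $B''$ is separated from $A''$. Since $Z\subset\overline{B'}\cup\overline{B''}$,
\[
Z\cap\overline{A'}\cap\overline{A''}\subset(\overline{A'}\cap\overline{B'})\cup(\overline{A''}\cap\overline{B''}).
\]
The claim follows from~\eqref{e:ind} and (D1).

\smallskip
For $\eps>0$, let $W_\eps$ be the set of $z\in Z$ such that $\diam f(A\cap U)\geq\eps$ for every neighborhood $U$ of $z$ in $X$. This set is closed.

\smallskip
\textbf{Step 2.} \emph{We have $\dim W_\eps\leq j-1$.}

Suppose not. By (D2), $W_\eps$ contains a nonempty compact set $W$ all of whose nonempty relatively open subsets have dimension at least $j$.
For $v\in T$, let
\[
A(v)=\{a\in A\mid d_T(f(a),v)<\eps/8\}.
\]

First suppose that some $\overline{A(v)}$ contains a nonempty relatively open subset $V$ of $W$.
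Let $A''=\{a\in A\mid d_T(f(a),v)\geq\eps/4\}$.
The definition of $W_\eps$ gives $W\subset\overline{A''}$.
So $V\subset Z\cap\overline{A(v)}\cap\overline{A''}$, which contradicts Step 1.

Hence $\overline{A(v)}\cap W$ is nowhere dense in $W$ for every $v$.
Let $U_1,U_2,\dots$ be those members of a countable base of $X$ that meet $W$.
Choose points $a_1',a_1'',a_2',a_2'',\dots$ in this order, with $a_\nu',a_\nu''\in A\cap U_\nu$, so that each lies outside $A(f(a))$ for every earlier point $a$.
This is possible: removing finitely many sets $\overline{A(v)}$ from $U_\nu$ leaves an open set that still meets $W\subset\bar A$, and therefore meets $A$.
The sets $\{a_\nu'\}$ and $\{a_\nu''\}$ are separated, and both closures contain $W$.
This again contradicts Step 1.

\smallskip
\textbf{Step 3.} \emph{We have $\dim Z\leq j$.}

Let $W_*=\bigcup_{\nu\geq1}W_{1/\nu}$. By Step 2 and (D1), $\dim W_*\leq j-1$.
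Since $T$ is complete, the limit
\[
g(z)=\lim_{a\to z,\ a\in A}f(a)
\]
exists for every $z\in Z\setminus W_*$, and $g$ is continuous on this set.
It is injective, because $f$ does not decrease distances.

Suppose $\dim Z\geq j+1$, and let $C\subset Z$ be a Cantor manifold of that dimension.
As $C\setminus W_*$ is dense in $C$, it contains two distinct points $z$ and $z'$.
Let $v$ be an interior point of the segment from $g(z)$ to $g(z')$, and put $E=W_*\cup g^{-1}(v)$.
The set $g^{-1}(v)$ has at most one point and $j\geq1$, so $\dim E\leq j-1\leq\dim C-2$ by (D1).
But $g$ maps $C\setminus E$ continuously into $T\setminus\{v\}$, and it sends $z$ and $z'$ to different components.
Thus $C\setminus E$ is disconnected, contrary to (D2).
\end{proof}

\begin{proof}[Proof of Theorem~\ref{t:top}]
Apply Proposition~\ref{p:rectangle} with $A=B=S$ and $I=\{1,\dots,k\}$.
\end{proof}

\section{Relation to Nagata dimension}\label{s:nagata}

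We first prove the upper bound in Theorem~\ref{t:nagata}.
It is the standard way of making covers at different scales nested, as in~\cite{LS}, and it does not need the doubling condition.

\begin{Prop}\label{p:nagup}
For every metric space $X$, we have $\tau(X)\leq\dim_N X+1$.
\end{Prop}

\begin{proof}
Suppose $X$ is $(m+1,r,cr)$-colorable for all $r$, and let $F\subset X$ be finite.
Put $\beta=3c+4$ and $r_j=\beta^j$ for $j\in\zz$. Let $\chi_j$ be a coloring which shows that $X$ is $(m+1,3r_j,3cr_j)$-colorable.
For a color $i$, an \emph{edge of level $j$} joins distinct points $x,y\in F$ if $\chi_j(x)=i$ and $d(x,y)\leq r_j$. We call $x$ its \emph{anchor}.
Let $G_{i,j}$ be the graph on $F$ formed by the edges of level at most $j$.

We claim that the components of $G_{i,j}$ have diameter at most $\beta r_j$.
For very negative $j$ there are no edges.
By induction, the components of $G_{i,j-1}$ have diameter at most $r_j$.
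So along a path in $G_{i,j}$, the anchors of the edges of level $j$ form a monochromatic $3r_j$-chain.
If there are such edges, then the ends of the path are within $2r_j$ of the first and last anchors.
In all cases the ends are at distance at most $(3c+4)r_j$, as claimed.

For $x\neq y$, let $u_i(x,y)$ be the minimum of $\diam F$ and of the numbers $\beta r_j$ for which $x$ and $y$ are connected in $G_{i,j}$.
This is an ultrametric and $u_i\geq d$.
If $r_{j-1}<d(x,y)\leq r_j$ and $i=\chi_j(x)$, then $u_i(x,y)\leq\beta r_j\leq\beta^2d(x,y)$.
\end{proof}

For the lower bound, we apply Theorem~\ref{t:top} to limits of rescaled balls.

\begin{Lemma}\label{l:local}
Let $X$ be doubling with $\tau(X)\leq k$.
For each $\delta>0$ there is an $\eps(\delta)>0$ such that every ball $B(x,R)$ in $X$ is $(k+1,\eps(\delta)R,\delta R)$-colorable.
\end{Lemma}

\begin{proof}
Otherwise there are balls $B_\nu$ which, after rescaling to radius $1$, are not $(k+1,1/\nu,\delta)$-colorable.
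They are uniformly doubling. By Gromov's compactness theorem, a subsequence converges in the Gromov--Hausdorff sense to a compact doubling space $Z$.
Each finite subset of $Z$ embeds with distortion at most $2$ in $B_\nu$ for large $\nu$, so $\tau(Z)\leq k$.
Theorem~\ref{t:top} gives $\dim Z\leq k$.

By (D3), $Z$ is $(k+1,s,\delta/2)$-colorable for some $s>0$.
For large $\nu$ there is a map $B_\nu\to Z$ that changes distances by less than $\min\{s,\delta\}/2$.
Pulling back the coloring shows that $B_\nu$ is $(k+1,s/2,\delta)$-colorable. This is a contradiction once $1/\nu\leq s/2$.
\end{proof}

We combine these colorings using the argument behind the finite union theorem for asymptotic dimension~\cite{BD}.

\begin{Lemma}\label{l:union}
Let $P,Q\subset X$. Suppose $P$ is $(q,s,S)$-colorable and $Q$ is $(q,s',S')$-colorable, where $s'\geq S+2s$.
Then $P\cup Q$ is $(q,s,S'+2S+2s)$-colorable.
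\end{Lemma}

\begin{proof}
Use the coloring of $Q$ on $Q$ and that of $P$ elsewhere.
In a monochromatic $s$-chain, each run of consecutive points outside $Q$ has diameter at most $S$.
So if the chain meets $Q$, its points in $Q$ form a monochromatic $s'$-chain, and all its other points are within $S+s$ of these.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{t:nagata}]
By Proposition~\ref{p:nagup}, it remains to show that $\tau(X)\leq k$ implies $\dim_NX\leq k$.

Given $R>0$, cover $X$ by the balls of radius $R$ around the points of a maximal $R$-separated set.
The centers can be divided into $N$ classes so that distinct centers in one class are more than $3R$ apart, where $N$ depends only on the doubling constant.
Let $X_j$ be the union of the balls of class $j$. Define
\[
\delta_1=1,\qquad \eps_j=\min\{\delta_j,\eps(\delta_j)\},\qquad \delta_{j+1}=\eps_j/3 .
\]
These numbers do not depend on $R$.
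Distinct balls in $X_j$ are at distance more than $R$, so $X_j$ is $(k+1,\eps_jR,\delta_jR)$-colorable by Lemma~\ref{l:local}.

Now apply Lemma~\ref{l:union} successively with $P=X_{j+1}$ and $Q=X_1\cup\dots\cup X_j$.
This is allowed because $\eps_j\geq\delta_{j+1}+2\eps_{j+1}$, and each step increases the diameter bound by at most $4\delta_{j+1}R$.
Since $\sum_{j\geq2}\delta_j\leq1/2$, the space $X$ is $(k+1,\eps_NR,3R)$-colorable.
As $R$ was arbitrary, $\dim_NX\leq k$.
\end{proof}

\begin{Example}\label{e:euclid}
Since $\dim_N\rr^m=m$, we have $m\leq\tau(\rr^m)\leq m+1$.
In particular, for each $D$ there is a finite subset of $\rr^m$ that has no tree cover of size $m-1$ and distortion $D$.
\end{Example}

\begin{Remark}
Neither inequality in Theorem~\ref{t:nagata} can be improved in general.
The line and the circle both have Nagata dimension $1$.
One tree covers the line, while the circle needs two by~\cite{RR}.
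\end{Remark}

\begin{Question}
Is $\tau(\rr^m)=m$ for all $m\geq3$?
\end{Question}

\end{document}
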